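\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Om}{\Omega}
\newcommand{\p}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\vu}{\mathbf{u}}
\newcommand{\vw}{\mathbf{w}}
\newcommand{\vm}{\mathbf{m}}
\newcommand{\vn}{\mathbf{n}}
\newcommand{\va}{\mathbf{a}}
\newcommand{\vb}{\mathbf{b}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\bS}{\mathsf{S}}
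\newcommand{\bR}{\mathsf{R}}
\newcommand{\bM}{\mathsf{M}}
\newcommand{\bI}{\mathsf{I}}
\newcommand{\bD}{\mathsf{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\dx}{\,{\rm d}x}
\newcommand{\dt}{\,{\rm d}t}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{\bf On Taylor's relaxation hypothesis for bounded weak solutions of ideal magnetohydrodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\centerline{\bf Abstract}
\noindent We study ideal magnetohydrodynamics, compressible or incompressible, on the three-dimensional torus. We prove that two continuous states are joined by a bounded weak solution if and only if they have the same mass, momentum and mean magnetic field and, when this mean vanishes, the same magnetic helicity. Thus the total helicity is the only constraint that the linking of field lines places on such solutions, as Taylor postulated for turbulent plasmas. We also show that a dense set of finite energy data gives rise to infinitely many global bounded solutions with non-increasing energy which reach a Woltjer--Taylor state of minimal energy in finite time. The main tools are convex integration and a filling theorem for closed $2$-forms with $F\wedge F=0$.

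\medskip
{\bf Keywords:} ideal magnetohydrodynamics, magnetic helicity, Taylor relaxation, weak solutions, convex integration

{\bf Mathematics Subject Classification.} 76W05, 35D30, 35Q35, 55Q25.

\section{Introduction}

An inviscid, perfectly conducting, barotropic fluid and the magnetic field it carries obey the equations of ideal magnetohydrodynamics (MHD):
\begin{equation}\label{C}
\left\{\begin{aligned}
&\p_t\vr+\Div(\vr\vv)=0,\\
&\p_t(\vr\vv)+\Div\big(\vr\vv\otimes\vv+\bM(\B)\big)+\nabla p(\vr)=0,\\
&\p_t\B=\curl(\vv\times\B),\qquad \Div\B=0 .
\end{aligned}\right.
\end{equation}
Here $\vr$ is the density, $\vv$ the velocity, $\B$ the magnetic field, $\bM(\B)=\frac12|\B|^2\bI-\B\otimes\B$, and $p(\vr)=\vr^\gamma$ with $\gamma>1$. We also treat the incompressible system
\begin{equation}\label{I}
\left\{\begin{aligned}
&\p_t\vv+\Div\big(\vv\otimes\vv+\bM(\B)\big)+\nabla\Pi=0,\qquad \Div\vv=0,\\
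&\p_t\B=\curl(\vv\times\B),\qquad \Div\B=0 .
\end{aligned}\right.
\end{equation}
The spatial domain is always $\Om=\R^3/\Z^3$.

Smooth solutions move the field lines with the fluid and so preserve all their topology. The simplest topological quantity is the magnetic helicity $\int\A\cdot\B\dx$, where $\curl\A=\B$. Building on Woltjer \cite{Wo}, Taylor \cite{Ta} postulated that in a turbulent plasma the total helicity survives and the other topological invariants do not. The plasma can then shed energy until it reaches the minimum compatible with its helicity.

For \emph{incompressible} fluids the survival of helicity is well understood. It is conserved by weak solutions in $L^3$, see Kang and Lee \cite{KL}, and in the ideal limit of Leray--Hopf solutions, see Faraco and Lindberg \cite{FaL}. Less integrable solutions need not conserve it \cite{BBV,FLS2}. Bounded solutions that do not conserve energy have been built by the convex integration method of De Lellis and Sz\'ekelyhidi \cite{DS1,DS2}, first under a symmetry reduction \cite{BLN}, and then in three dimensions by Faraco, Lindberg and Sz\'ekelyhidi \cite{FLS1,FLS2}. The paper \cite{FLS2} is the closest to ours. It relaxes Ohm's law to $\E\cdot\B=0$, lifts piecewise constant solutions of the relaxed Faraday system to solutions of \eqref{I}, and obtains dissipative bounded solutions with any value of the helicity. H\"older continuous solutions were constructed in \cite{EPP,GS1}; see \cite{GS2} for the Onsager conjecture.

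Less is known for \emph{compressible} fluids. Feireisl and Li \cite{FL} constructed global weak solutions in the presence of resistivity, using the parabolic character of the induction equation. They pointed out that global solvability of the inviscid system, resistive or not, was largely open. Klingenberg and Markfelder \cite{KM} treated the ideal system for piecewise constant data with a symmetry. Without a magnetic field, admissible solutions exist for dense sets of data \cite{SW,CVY,BM}, and for all data in the incompressible case \cite{DW}.

The second half of Taylor's hypothesis, that nothing but helicity survives, has to our knowledge remained open. Helicity is the only regular integral invariant of volume-preserving diffeomorphisms \cite{EPT}, but this gives no evolution leading from one field to another. For smooth evolutions there are in fact further obstructions: linked flux tubes can trap energy even when the helicity is zero \cite{FH}. We prove the following.
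\begin{itemize}
\item Mass, momentum, mean field and helicity are the only obstructions to joining two continuous states by a bounded weak solution of \eqref{C} or \eqref{I}, see Theorem \ref{T1}.
\item For an $L^2$-dense set of data, \eqref{I} has infinitely many bounded solutions with non-increasing energy that reach a Taylor state in finite time, see Theorem \ref{T2} and Corollary \ref{Cdense}.
\item The same holds for \eqref{C} with any $\gamma>1$, see Theorem \ref{T3}.
\end{itemize}

Section \ref{P} states the first result, and Section \ref{ref} introduces subsolutions. Section \ref{fill} contains the topological core of the paper. The convex integration is carried out in Section \ref{osc}. Relaxation is proved in Section \ref{adm} for incompressible and in Section \ref{ext} for compressible fluids.

\section{Preliminaries and the main result}\label{P}

We write $\av f=\int_\Om f\dx$, and $\|\cdot\|_q$ for the $L^q$ norm. When dealing with \eqref{I} we set $\vr\equiv1$.

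\begin{Definition}
A \emph{bounded weak solution} of \eqref{C} on a time interval is a triple $[\vr,\vv,\B]$ of bounded measurable functions, with $\vr$ bounded away from zero, that satisfies \eqref{C} in the sense of distributions. For \eqref{I} the definition is the same, with a bounded pressure $\Pi$.
\end{Definition}

The equations make $\vr$, $\vr\vv$ and $\B$ weakly continuous in $L^2(\Om)$ up to the ends of the interval. Initial and terminal values are understood in this sense. Solutions with matching values can be concatenated.

For a solenoidal field $\B$, let $\curl^{-1}\B$ be the solenoidal field of zero mean whose curl is $\B-\av\B$, and put
\[
\HH(\B)=\int_\Om\B\cdot\curl^{-1}\B\dx .
\]
We write $\B^0\sim\B^1$ if $\av{\B^0}=\av{\B^1}$ and, in case this mean vanishes, $\HH(\B^0)=\HH(\B^1)$. When $\av\B\ne0$, even smooth solutions do not conserve $\HH$.

\begin{Theorem}\label{T1}
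Let $T>0$. Let $[\vr^i,\vv^i,\B^i]$, $i=0,1$, be continuous on $\Om$, with $\vr^i>0$ and $\Div\B^i=0$. System \eqref{C} has a bounded weak solution taking these values at $t=0$ and $t=T$ if and only if
\begin{equation}\label{inv}
\av{\vr^0}=\av{\vr^1},\qquad \av{\vr^0\vv^0}=\av{\vr^1\vv^1},\qquad \B^0\sim\B^1 .
\end{equation}
In that case it has infinitely many. The same is true of \eqref{I} if $\vr^i\equiv1$ and $\Div\vv^i=0$.
\end{Theorem}

\begin{Remark}
A field of zero mean and zero helicity, such as three untwisted flux tubes forming the Borromean rings, can therefore be annihilated completely. Joining a state to itself repeatedly also gives global bounded weak solutions for all continuous data, with no resistivity and no symmetry. As in \cite{FL}, the energy of these solutions may jump up at $t=0$. We return to this in Sections \ref{adm} and \ref{ext}.
\end{Remark}

The next three sections prove Theorem \ref{T1}.

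\section{Reformulation and subsolutions}\label{ref}

We take as unknown $z=(\vr,\vm,\bS,\B,\E)$, with $\bS$ a symmetric matrix, subject to the linear equations
\begin{align}
\p_t\vr+\Div\vm&=0, & \p_t\vm+\Div\bS&=0,\label{L1}\\
\p_t\B+\curl\E&=0, & \Div\B&=0.\label{L2}
\end{align}
As in \cite{FLS1,FLS2} we keep one nonlinear constraint: $z$ takes values in
\[
\ZZ=\{z:\ \vr>0,\ \E\cdot\B=0\}.
\]
For $z\in\ZZ$ put $\vv=\vr^{-1}\vm$ and
\[
\bR=\bS-\vr\vv\otimes\vv-p(\vr)\bI-\bM(\B),\qquad \G=\E+\vv\times\B .
\]
System \eqref{C} is \eqref{L1}, \eqref{L2} together with $\bR=0$ and $\G=0$. With $P=p/(\gamma-1)$, the energy is
\[
\EE=\int_\Om\Big(\tfrac12\vr|\vv|^2+P(\vr)+\tfrac12|\B|^2\Big)\dx,
\]
and we define the relaxed energy density
\begin{equation}\label{e}
e(z)=\tfrac12\vr|\vv|^2+P+\tfrac12|\B|^2+\tfrac12\tr\bR
=\tfrac12\tr\bS+P-\tfrac32p+\tfrac14|\B|^2 .
\end{equation}
In the incompressible case we put $p=P=0$.

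Let $I$ be a bounded open interval. A space-time set is \emph{negligible} if it meets \emph{every} time slice in a Lebesgue null set. A function on $I\times\Om$ is \emph{regular} if it is bounded, and continuous on an open set with negligible complement. Pointwise statements about regular functions refer to such an open set. By dominated convergence, regular functions belong to $C(I;L^q(\Om))$ for $q<\infty$.

\begin{Definition}
A \emph{subsolution} is a regular $\ZZ$-valued solution of \eqref{L1}, \eqref{L2} with $\inf\vr>0$. In the incompressible case $\vr\equiv1$, and the momentum equation is required to hold only up to the gradient of a bounded function. The \emph{end values} of a subsolution are the weak limits of $(\vr,\vm,\B)$ at the ends of $I$.

A \emph{Faraday path} from $\B^0$ to $\B^1$ is a regular solution of \eqref{L2} with $\E\cdot\B=0$ that equals $(\B^0,0)$ near the left end of $I$ and $(\B^1,0)$ near the right end.
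\end{Definition}

No sign is imposed on $\bR$ at this stage. Faraday paths can be reversed, concatenated, and run at any speed; $\E$ is then multiplied by the speed.

\begin{Lemma}\label{Lnec}
A bounded solution of \eqref{L2} with $\E\cdot\B=0$ satisfies $\B(t)\sim\B(t')$ for all $t,t'$. In particular, conditions \eqref{inv} are necessary.
\end{Lemma}
\begin{proof}
The means of $\vr$, $\vm$, $\B$ are conserved. If $\av\B=0$, the spatial mollifications satisfy $\frac{d}{dt}\HH(\B_\ell)=-2\int\E_\ell\cdot\B_\ell\dx$. Integrate in time and let $\ell\to0$.
\end{proof}

We denote by $\RR$ a fixed Fourier multiplier of order $-1$ that maps vector fields of zero mean to symmetric matrix fields, with $\Div\RR f=f$. If $(\vr,\vm,\bS)$ is any triple for which $\av\vr$ and $\av\vm$ are constant in time, the successive replacements
\begin{equation}\label{corr}
\vm\mapsto\vm-\nabla\Delta^{-1}(\p_t\vr+\Div\vm),\qquad \bS\mapsto\bS-\RR(\p_t\vm+\Div\bS)
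\end{equation}
turn it into a solution of \eqref{L1}.

Finally, we identify $(\B,\E)$ with the space-time $2$-form
\[
F=\iota_{\B}(dx_1\wedge dx_2\wedge dx_3)+(\E\cdot dx)\wedge dt,
\]
where $\iota$ is the interior product. Then \eqref{L2} reads $dF=0$, and $\E\cdot\B=0$ reads $F\wedge F=0$.

\section{A filling theorem for the Faraday system}\label{fill}

\begin{Theorem}\label{Tfill}
Let $Q=(0,1)^4$, and let $F$ be a continuous closed $2$-form on $\overline Q$ with $\int_QF\wedge F=0$. There is a $2$-form $F'$ on $Q$, locally constant outside a locally finite union of tetrahedra, such that
\[
F'\wedge F'=0,\qquad \|F'\|_\infty\le C\|F\|_\infty,\qquad d\big((F'-F)\mathbf 1_Q\big)=0\ \text{ in }\R^4 .
\]
The constant $C$ is absolute.
\end{Theorem}

We construct $F'$ locally as a multiple of the pull-back of an area form under a map into $S^2$. This representation is familiar in fluid mechanics \cite{KuM}. The multiple, a quantum of flux, will shrink towards $\p Q$. Rounding real cochains and cancelling Hopf invariants across $3$-cells are techniques of Chambers, Manin and Weinberger \cite{CMW}, who use them at a single scale to construct null-homotopies. Here they are used at infinitely many scales.

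We normalize $\|F\|_\infty=1$. Constants implied by $\lesssim$ are absolute.

\subsection{Triangulation and primitives}

Let $r(x)=\dist(x,\p Q)$. Subdividing a Whitney decomposition into dyadic cubes, we fix a locally finite triangulation of $Q$ whose simplices have finitely many shapes. Each simplex of positive dimension has diameter comparable to its distance from $\p Q$. For a simplex $\sigma$ define the integer $k(\sigma)$ and the quantum $q_\sigma$ by
\[
2^{-k(\sigma)-1}<\min\{r(i):\ i\text{ a vertex of }\sigma\}\le2^{-k(\sigma)},\qquad q_\sigma=4^{-k(\sigma)} .
\]
If $\tau$ is a face of $\sigma$, then $0\le k(\sigma)-k(\tau)\lesssim1$. In particular $q_\tau\in q_\sigma\Z$.

Cochains are real and have no condition on their support. The coboundary is denoted by $\delta$. Since $Q$ is contractible, every cocycle of positive degree is a coboundary. A \emph{PL form} is a form that is polynomial on each simplex of some subdivision, with matching pull-backs to common faces.

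\begin{Lemma}\label{Lprim}
Let $H$ be the sum of a continuous closed $2$-form and a closed PL $2$-form, with $|H|\lesssim1$. Suppose that $\int_\tau H=\delta b(\tau)$ for all triangles $\tau$, where $|b(\sigma)|\lesssim q_\sigma$ for all edges $\sigma$. Then $H\mathbf 1_Q$ is closed in $\R^4$, and $\int_QH\wedge H'=0$ for every bounded closed $2$-form $H'$ on $Q$.
\end{Lemma}
\begin{proof}
We use the classical \v Cech--de Rham gluing formula. On the open star $U_i$ of a vertex $i$, let $A_i$ be the Poincar\'e primitive of $H$ centred at $i$, so that $\int_{[x,x']}A_i=\int_{[i,x,x']}H$. On $U_i\cap U_j$ put
\[
g_{ij}(x)=\int_{[i,j,x]}H-b([i,j]),\qquad g_{ii}=0.
\]
Stokes' theorem on the tetrahedra $[i,j,x,x']$ and $[i,j,l,x]$ gives $dg_{ij}=A_i-A_j$ and $g_{ij}+g_{jl}=g_{il}$. Moreover $|A_i|\lesssim r$ and $|g_{ij}|\lesssim r^2$.

Take a partition of unity $\chi_i\in C_c^\infty(U_i)$ with $|d\chi_i|\lesssim1/r$, and set
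\[
\beta=\sum_i\chi_iA_i-\sum_{i,j}g_{ij}\chi_i\,d\chi_j .
\]
Then $|\beta|\lesssim r$. Since $\sum d\chi_j=0$, we have $d\beta=H-\sum g_{ij}\,d\chi_i\wedge d\chi_j$. The last sum vanishes, because $g_{ij}=g_{lj}-g_{li}$ on $U_l$. So $d\beta=H$.

Let $\eta_s\in C_c^\infty(Q;[0,1])$ equal $1$ on $\{r>s\}$, with $|d\eta_s|\lesssim1/s$. The form $d\eta_s\wedge\beta$ is bounded uniformly in $s$ and vanishes on $\{r>s\}$. Hence $d(\eta_s\beta)\to H\mathbf 1_Q$ in $L^1$ as $s\to0$, and both claims follow.
\end{proof}

\subsection{Proof of Theorem \ref{Tfill}}

We model $S^2$ by the polyhedron $(\R^2/\Z^2)/\{\pm1\}$, with base point $0$ and the flat area form $\omega$ of total area $1$. The doubling map $\Psi(y)=2y$ is piecewise linear (PL), fixes $0$, and satisfies $\Psi^*\omega=4\omega$. We use the following classical facts, see e.g.\ \cite{GM}.
\begin{itemize}
\item A null-homotopic PL map from the boundary of a simplex to $S^2$ has a PL extension to the simplex.
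\item If $\sigma$ is a $4$-simplex and $\phi:\p\sigma\to S^2$ is PL, there is a PL $1$-form $\alpha$ on $\sigma$ with $d\alpha=\phi^*\omega$ on $\p\sigma$. The Hopf invariant $\int_{\p\sigma}\alpha\wedge d\alpha$ identifies $\pi_3(S^2)$ with $\Z$. Composition with $\Psi$ multiplies it by $16$.
\item On a tetrahedron, the extensions of a given boundary map differ, up to homotopy relative to the boundary, by elements of $\pi_3(S^2)$. Every element occurs.
\end{itemize}

We construct PL maps $\phi_\sigma:\sigma\to S^2$, by induction on the dimension, such that
\begin{equation}\label{comp}
\phi_\sigma|_\tau=\Psi^{k(\sigma)-k(\tau)}\circ\phi_\tau\qquad\text{whenever }\tau\subset\sigma .
\end{equation}
The forms $q_\sigma\phi_\sigma^*\omega$ then match on common faces.

Order the vertices, so that each simplex is identified with a standard one. Every choice below depends only on a bounded number of integers of bounded size. We make it once for each set of values of these integers. All maps and forms then come from a finite list independent of $F$. By scaling, $|q_\sigma\phi_\sigma^*\omega|\lesssim1$.

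\medskip\noindent
{\bf Step 1. The $3$-skeleton.} The cocycle $\tau\mapsto\int_\tau F$ equals $\delta a$ for some $1$-cochain $a$. On each edge $\sigma$, round $a(\sigma)$ to a nearest element $a(\sigma)+b(\sigma)$ of $q_\sigma\Z$. Then $c=\delta(a+b)$ satisfies $c(\tau)\in q_\tau\Z$ and $|c(\tau)|\lesssim q_\tau$.

Map vertices and edges to $0$. On a triangle $\tau$, let $\phi_\tau$ have degree $c(\tau)/q_\tau$. For a tetrahedron $\sigma$, the boundary map prescribed by \eqref{comp} has degree $\delta c(\sigma)/q_\sigma=0$, so it extends to $\sigma$.

\medskip\noindent
{\bf Step 2. The obstruction has a small real primitive.} For a $4$-simplex $\sigma$, let $h(\sigma)\in q_\sigma^2\Z$ be $q_\sigma^2$ times the Hopf invariant of the boundary map prescribed by \eqref{comp}. With $\alpha_\sigma$ as in the second fact above, put $\widetilde F=q_\sigma\,d\alpha_\sigma$ on $\sigma$. This is a closed PL form on $Q$, with $|\widetilde F|\lesssim1$ and
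\[
\int_\tau(\widetilde F-F)=\delta b(\tau),\qquad \int_\sigma\widetilde F\wedge\widetilde F=h(\sigma).
\]
Lemma \ref{Lprim}, with $H=\widetilde F-F$ and $H'=\widetilde F+F$, gives $\int_Q\widetilde F\wedge\widetilde F=\int_QF\wedge F=0$.

Let $g$ be the density of $\widetilde F\wedge\widetilde F$, and fix $\varphi\in C_c^\infty(Q)$ with integral $1$. Bogovskii's formula
\[
Y(x)=\int_Qg(y)(x-y)\int_1^\infty\varphi\big(y+s(x-y)\big)s^3\,ds\,dy
\]
defines a continuous vector field with divergence $g$. Its kernel is $O(|x-y|^{-3})$, and it vanishes unless $x$ lies on a segment from $y$ to the support of $\varphi$. In that case $|x-y|\lesssim r(x)$, because $r$ is concave. Hence $|Y|\lesssim r$. The fluxes $f(\tau)$ of $Y$ through the tetrahedra therefore satisfy
\[
\delta f=h,\qquad |f(\tau)|\lesssim q_\tau^2 .
\]

\noindent
{\bf Step 3. The primitive can be quantized.} We first find $f_0$, with no bound, such that $\delta f_0=h$ and $f_0(\tau)\in q_\tau^2\Z$.

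Fix a $4$-simplex $\sigma$ and a vertex $i_0$ of $\sigma$ nearest to $\p Q$. Let $\ell\ge r$ be the distance to a facet of $Q$ nearest to $i_0$. This function is affine and not constant, so there is an infinite edge path $i_0,i_1,\dots$ along which it strictly decreases. Pass through the stars of these vertices in turn. This gives a chain of adjacent $4$-simplices that starts at $\sigma$, eventually leaves every compact subset of $Q$, and crosses only tetrahedra $\tau$ containing some $i_n$. For these, $k(\tau)\ge k(\sigma)$.

Sending the flux $h(\sigma)$ along the chain defines a $3$-cochain with values in $q_\sigma^2\Z\subset q_\tau^2\Z$. Its coboundary is $h(\sigma)$ on $\sigma$ and zero elsewhere. Let $f_0$ be the sum of these cochains over all $\sigma$. The sum is finite at each $\tau$, since only finitely many $\sigma$ have $k(\sigma)\le k(\tau)$.

Now $f-f_0=\delta u$ for some $2$-cochain $u$. On each triangle $\tau$, round $u(\tau)$ to a nearest $u'(\tau)\in q_\tau^2\Z$. Then $f'=f_0+\delta u'=f+\delta(u'-u)$ satisfies
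\[
\delta f'=h,\qquad f'(\tau)\in q_\tau^2\Z,\qquad |f'(\tau)|\lesssim q_\tau^2 .
\]

\noindent
{\bf Step 4. Conclusion.} On each tetrahedron $\tau$, change $\phi_\tau$ by the element $-f'(\tau)/q_\tau^2$ of $\pi_3(S^2)$, keeping its boundary values. The Hopf invariant on the boundary of a $4$-simplex $\sigma$ becomes
\[
\frac{h(\sigma)}{q_\sigma^2}-\sum_{\tau\subset\p\sigma}\pm16^{k(\sigma)-k(\tau)}\frac{f'(\tau)}{q_\tau^2}=\frac{h(\sigma)-\delta f'(\sigma)}{q_\sigma^2}=0 .
\]
So the boundary map has a PL extension $\phi_\sigma$. Put $F'=q_\sigma\phi_\sigma^*\omega$ on $\sigma$. This form is closed and piecewise constant, and $|F'|\lesssim1$. It satisfies $F'\wedge F'=0$, because $\omega\wedge\omega=0$. Finally $\int_\tau(F'-F)=\delta b(\tau)$ on triangles, so $(F'-F)\mathbf 1_Q$ is closed by Lemma \ref{Lprim}. \qed

\subsection{Faraday paths}

\begin{Corollary}\label{Creg}
Let $F$ be a continuous closed $2$-form on $\{(t,y)\in[-2,2]\times[-1,1]^3\}$, with $F\wedge F=0$ for $|t|\ge1$ and $\int F\wedge F=0$. There is a regular $F'$, equal to $F$ near $t=\pm2$, such that $F'\wedge F'=0$, $\|F'\|_\infty\le C\|F\|_\infty$, and the extension of $F'-F$ by zero is closed.
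\end{Corollary}
\begin{proof}
In the coordinates $(t-|y|^2/10,\,y)$, the set $\{|t-|y|^2/10|<3/2\}$ is a box. It contains $\{|t|\le1\}$. Apply Theorem \ref{Tfill} there, and keep $F$ elsewhere. In these coordinates the time slices are paraboloids, which meet every hyperplane in a null set. So $F'$ is regular.
\end{proof}

If $\B^0\sim\B^1$ are continuous, there is a continuous field $\va$ with
\begin{equation}\label{a}
\curl\va=\B^1-\B^0,\qquad \int_\Om\va\cdot(\B^0+\B^1)\dx=0 .
\end{equation}
Indeed, for $\va=\curl^{-1}(\B^1-\B^0)$ the integral is $\HH(\B^1)-\HH(\B^0)$. If $\av{\B^0}\ne0$, we cancel it by adding to $\va$ a multiple of $\av{\B^0}$. Note that $\|\va\|_\infty\to0$ as $\|\B^1-\B^0\|_\infty\to0$ with $\B^0$ fixed.

\begin{Corollary}\label{Cpath}
Any two continuous solenoidal fields $\B^0\sim\B^1$ are joined by a Faraday path with $|\B|\le C(\|\B^0\|_\infty+\|\B^1\|_\infty+\|\va\|_\infty)$.
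\end{Corollary}
\begin{proof}
Let $\theta(t)$ rise smoothly from $0$ to $1$ on $[-1,1]$. The fields $\B=\B^0+\theta\curl\va$ and $\E=-\theta'\va$ solve \eqref{L2}, and $\iint\E\cdot\B\dx\dt=0$ by \eqref{a}. Apply Corollary \ref{Creg} on a fundamental cube of $\Om$ and extend periodically.
\end{proof}

\section{Oscillatory lemma and convex integration}\label{osc}

The scheme follows the general pattern of \cite{DS1,DS2,FLS2}. To preserve $\E\cdot\B=0$, we perturb $F$ only by pulling it back under maps of space-time. Related devices appear in \cite{FLS1,EPP}.

\subsection{Laminates}

Let $\zeta=(\vr,\vm,\bS,F)\in\ZZ$. A direction $\hat\zeta=(\hat\vr,\hat\vm,\hat\bS,\hat F)$ is a \emph{wave} at $\zeta$ if, for some unit vector $\vn$, some $c\in\R$ and some $X\in\R^4$,
\begin{gather}
\hat\vm\cdot\vn=c\hat\vr,\qquad \hat\bS\vn=c\hat\vm,\label{jump}\\
\hat F=\xi\wedge\iota_XF,\qquad\text{where }\xi=\vn\cdot dx-c\,dt .\notag
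\end{gather}
A direction is \emph{allowed} at $\zeta$ if it is a limit of waves at $\zeta$ having the same component $\hat\vr$ as itself. A \emph{laminate} with barycentre $\zeta$ is a probability measure obtained from $\delta_\zeta$ by finitely many splittings. A splitting replaces an atom by two points of $\ZZ$ with the same barycentre, whose difference is allowed at that atom. We need two families of allowed directions.

\medskip\noindent
(I) \emph{If $\G\ne0$ and $\hat\B\perp\G$, then $(0,0,0,\hat\B,-\vv\times\hat\B)$ is a wave.}

For $X=\p_t+\vv\cdot\nabla$ we have $\iota_XF=-\G\cdot dx+(\G\cdot\vv)dt$. With $c=\vv\cdot\vn$, the form $\xi\wedge\iota_XF$ has magnetic part $\G\times\vn$ and electric part $-\vv\times(\G\times\vn)$. Choose $\vn$ so that $\G\times\vn\neq0$ is parallel to $\hat\B$, and rescale $X$.

\medskip\noindent
(II) \emph{Let $\E=-\mathbf V\times\B$, $\vn\perp\B$, $c=\mathbf V\cdot\vn$, and assume \eqref{jump}. Then $(\hat\vr,\hat\vm,\hat\bS,\kappa\B,\kappa\E-\hat\vw\times\B)$ is allowed for all $\kappa\in\R$ and $\hat\vw\perp\vn$.}

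This is clear if $\B=0$. Otherwise $-\hat\vw\times\B=\mu\vn$ for some $\mu$. The forms $\iota_XF$ are exactly those vanishing on the kernel of $F$, which is spanned by $\p_t+\mathbf V\cdot\nabla$ and $\B\cdot\nabla$. The form $\xi$ is one of them, and $F=\xi\wedge\alpha$ for another one, $\alpha$. As $h\to0$,
\[
(\xi-h\,dt)\wedge(\kappa\alpha+\mu\xi/h)\to\kappa F+\mu\,(\vn\cdot dx)\wedge dt .
\]
Moreover, \eqref{jump} holds with $c+h$ in place of $c$ for the triple $\hat\vr$, $\hat\vm+h\hat\vr\vn$, $\hat\bS+h(\hat\vm\otimes\vn+\vn\otimes\hat\vm)+h^2\hat\vr\,\vn\otimes\vn$. This proves (II).

\medskip
Quantities evaluated at the atoms of a laminate carry a prime.

\begin{Lemma}\label{Lalg}
Let $\zeta\in\ZZ$ and $s=|\G|^{1/2}$.

{\rm(a)} $\zeta$ is the barycentre of a laminate whose atoms satisfy $\vr'=\vr$, $\G'=0$, $|\vv'-\vv|\le s$, $|\B'-\B|\le2s$ and $|\bR'-\bR|\le Cs(|\B|+s+\vr s)$.

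{\rm(b)} If $\G=0$ and $\bR\ge\delta\bI$ with $\delta\ge0$, then $\zeta$ is the barycentre of a laminate whose atoms satisfy $\vr'=\vr$, $\B'=\B$, $\G'=0$, $\bR'=\delta\bI$ and $\vr|\vv'-\vv|^2\le\tr\bR$.
\end{Lemma}
\begin{proof}
Suppose that $\G=-\kappa\vu\times\B$ for some $\kappa\in\R$ and $\vu\in\R^3$. Consider the two states with density $\vr$ and
\[
\vv_\pm=\vv\pm\vu,\quad \B_\pm=(1\pm\kappa)\B,\quad \E_\pm=-\vv_\pm\times\B_\pm,\quad \bS_\pm=\bS\pm\vr(\vv\otimes\vu+\vu\otimes\vv).
\]
Their midpoint is $\zeta$. Half their difference is of type (II), with $\mathbf V=\vv+\kappa\vu$, $\hat\vw=(1-\kappa^2)\vu$ and $\vn\perp\vu,\B$. They satisfy
\[
\G_\pm=0,\qquad \bR_\pm=\bR+\bM(\B)-\bM(\B_\pm)-\vr\vu\otimes\vu .
\]

For (a), assume $s>0$. First split $\B$ into $\B\pm\hat\B$ by (I), with $|\hat\B|=s$ and $\hat\B\perp\B,\G$. This leaves $\vr,\vm,\bS,\G$ unchanged, and the new fields have modulus at least $s$. At each of the two atoms apply the splitting above with $\kappa=s/|\B|$ and $\vu\perp\B$. This is possible since $\G\perp\B$, and it gives $|\vu|=s$.

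For (b), write $\bR-\delta\bI=\vr\sum_{i=1}^3\vu_i\otimes\vu_i$ with orthogonal $\vu_i$, and split three times with $\kappa=0$.
\end{proof}

\subsection{Oscillatory lemma}

We write $O^t$ for the slice of a set $O$ at time $t$.

\begin{Lemma}\label{Lloc}
Let $\nu=\sum\nu_i\delta_{\zeta_i}$ be a laminate with barycentre $\zeta$, and let $\eta>0$. There is $\eta'>0$ with the following property. Let $O\subset\R^4$ be bounded and open, and let $z:O\to\ZZ$ be continuous, with $dF=0$ and $|z-\zeta|<\eta'$. Then there are disjoint open sets $O_i$, covering $O$ up to a negligible set, and a continuous $z':\bigcup O_i\to\ZZ$, such that $(z'-z)\mathbf 1_O$ solves \eqref{L1}, \eqref{L2} in $\R^4$ and
\[
|z'-\zeta_i|<\eta\ \text{ on }O_i,\qquad \big||O_i^t|-\nu_i|O^t|\big|\le\eta|O^t|\ \text{ for all }t .
\]
If all atoms have the same density, then $\vr'=\vr$.
\end{Lemma}
\begin{proof}
Since $O$ is arbitrary, induction reduces the claim to a single splitting, into $\zeta_0=\zeta-\theta\hat\zeta$ and $\zeta_1=\zeta+(1-\theta)\hat\zeta$ with weights $1-\theta$ and $\theta$. By approximation we may assume that $\hat\zeta$ is a wave. Write $y=(t,x)$, and fix a small $\eta_1>0$.

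\emph{A scalar potential.} For $j\ge2$, let $\varphi_j\ge0$ be smooth and $1$-periodic, with mean $1$ and support within $2^{-j}$ of $\Z$. Put
\[
g_j(\mu,s)=\int_0^\mu\varphi_j(s-s')\,ds'-\mu ,
\]
and let $G_j$ be its periodic fourth primitive in $s$ with zero mean. Both vanish for $\mu=0$ and $\mu=1$. Take cut-offs $\chi_j\in C_c^\infty(O;[0,1])$ that eventually equal $1$ near any given compact subset of $O$. Starting from $\mu_2=\theta$ and $u_2=0$, set
\[
\mu_{j+1}=\mu_j+\chi_j\,g_j(\mu_j,\lambda_j\xi\cdot y),\qquad
u_{j+1}=u_j+\lambda_j^{-4}\chi_j\,G_j(\mu_j,\lambda_j\xi\cdot y).
\]
Then $0\le\mu_j\le1$ and $u_j\in C_c^\infty(O)$. If the $\lambda_j$ grow fast enough,
\begin{equation}\label{pot}
|D^4u_j-(\mu_j-\theta)\xi^{\otimes4}|\le\eta_1,\qquad |D^3u_j|\le\eta_1\dist(\cdot,\p O).
\end{equation}

For $i=0,1$, let $O_i$ be the union over $j$ of the interiors of $\{\mu_j=i\}$. Near each point of $O_0\cup O_1$ both sequences are eventually independent of $j$. A point near which $\chi_j=1$ lies in $O_0\cup O_1$, unless $\lambda_j\xi\cdot y$ is within $2^{-j}$ of $0$ or of $\mu_j(y)$ modulo $1$. For large $\lambda_j$, integration along lines parallel to $\vn$ shows that these exceptional points have measure at most $C(O)2^{-j}$ in every slice. So $O\setminus(O_0\cup O_1)$ is negligible. Since $\int_{O^t}(\vn\cdot\nabla)^4u_j\dx=0$, \eqref{pot} gives $\big||O_1^t|-\theta|O^t|\big|\le\eta_1|O^t|$.

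\emph{The fluid variables.} Let $\Lambda=\Delta\bI-\nabla\otimes\nabla$, an operator in $x$. Add to $(\vr,\vm,\bS)$ the triple
\[
\Big(\hat\vr\Delta^2,\ \ \Delta\Lambda\hat\vm-\hat\vr\,\p_t\nabla\Delta,\ \
\hat\vr\,\p_t^2\nabla^2-\p_t(\nabla\otimes\Lambda\hat\vm+\Lambda\hat\vm\otimes\nabla)+\Lambda\hat\bS\Lambda\Big)u_j .
\]
It solves \eqref{L1}, because $\Div\Lambda=0$. By \eqref{jump} and \eqref{pot} it equals $(\mu_j-\theta)(\hat\vr,\hat\vm,\hat\bS)+O(\eta_1)$.

\emph{The electromagnetic variables.} Let $\psi_j=(\vn\cdot\nabla)^3u_j$ and $\Phi_j(y)=y+\psi_j(y)X$. If $\eta_1|X|<1$, then $\Phi_j$ maps $O$ into $O$, and it is the identity near $\p O$. Replace $F$ by
\[
\Phi_j^*F=F\circ\Phi_j+d\psi_j\wedge\iota_X(F\circ\Phi_j).
\]
This form is closed, its exterior square vanishes, and it equals $F$ near $\p O$. By \eqref{pot}, it differs from $F$ by $(\mu_j-\theta)\hat F+O(\eta_1+\eta')$.

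The modified fields converge boundedly on $O_0\cup O_1$ as $j\to\infty$. For small $\eta_1$ and $\eta'$, their limit $z'$ has all the required properties.
\end{proof}

\begin{Lemma}[Oscillatory lemma]\label{Losc}
Let $z$ be a subsolution with values in a compact set $K\subset\ZZ$, and let each $\zeta\in K$ be the barycentre of a laminate $\nu_\zeta$. Let $V\subset\ZZ\times\ZZ$ be relatively open and contain $(\zeta,\zeta')$ for every $\zeta\in K$ and every atom $\zeta'$ of $\nu_\zeta$. Let $f_1,\dots,f_l$ be continuous on $\ZZ\times\ZZ$, with $\int f_j(\zeta,\cdot)\,d\nu_\zeta<0$ for $\zeta\in K$.

Then there is a subsolution $z'$ with the same end values such that
\[
(z,z')\in V,\qquad \int_\Om f_j(z,z')\dx\le0\quad\text{for all }t\text{ and }j .
\]
If each $\nu_\zeta$ has constant density, then $\vr'=\vr$.
\end{Lemma}
\begin{proof}
For each $\zeta\in K$ apply Lemma \ref{Lloc}. If $\eta$ and $\eta'$ are small enough, its conclusion implies $\inf\vr'>0$, $(z,z')\in V$, and $\int_{O^t}f_j(z,z')\dx\le0$ for all $t$. Cover $K$ by finitely many of the resulting $\eta'$-balls.

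Decompose the open set on which $z$ is continuous into countably many dyadic cubes of the coordinates $(t+x_1,x)$, so small that $z$ maps each into one of these balls. The faces of the cubes form a negligible set. Modify $z$ in the interior of each cube by Lemma \ref{Lloc}.

Only finitely many laminates occur, so $z'$ is bounded and $\inf\vr'>0$. The extension of $z'-z$ by zero solves \eqref{L1}, \eqref{L2} on $\R\times\Om$. Hence $z'$ is a subsolution with the same end values.
\end{proof}

\subsection{Convex integration scheme}

\begin{Proposition}\label{Pci}
There is an absolute constant $c_0>0$ with the following property. Let $L\ge1$ and $0<\delta\le1$, and let $z$ be a subsolution on $I\times\Om$ with
\[
\vr,|\B|\le L,\qquad \bR\ge\delta\bI,\qquad |\G|^{1/2}\le c_0\delta/L .
\]
Let $\Gamma$ be bounded and continuous on $I$, with $\Gamma\ge\av{e(z)}$. Then there is a bounded weak solution with the same density and end values as $z$, whose energy equals $\Gamma(t)$ for every $t\in I$.
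\end{Proposition}
\begin{proof}
Adding $\frac23(\Gamma-\av{e(z)})\bI$ to $\bS$ preserves the equations and achieves $\av{e(z)}=\Gamma$. We call this the \emph{adjustment}. Let $z_0$ be $z$ adjusted, and put $\delta_k=4^{-k}\delta$. We construct subsolutions $z_k$, with the same density and end values, such that
\begin{equation}\label{ind}
|\B_k|\le2L-\delta_k,\quad \bR_k\ge\delta_k\bI,\quad |\G_k|^{1/2}\le c_0\delta_k/L,\quad |\Gamma-\av{e(z_k)}|\le\delta_k/10 .
\end{equation}

Adjust $z_k$. This changes the eigenvalues of $\bR_k$ by at most $\delta_k/15$. At each point of the closure of the range, apply Lemma \ref{Lalg}(a). This changes $\bR$ and $\B$ by at most $Cc_0\delta_k$. For small $c_0$ the atoms thus have $\bR'\ge2\delta_{k+1}\bI$, and Lemma \ref{Lalg}(b) splits them into atoms with $\bR'=2\delta_{k+1}\bI$ and $\G'=0$.

By \eqref{e}, the mean of $e$ over the resulting laminate exceeds its value at the barycentre by a quarter of the variance of $\B$. This is at most $|\G_k|<\delta_{k+1}/10$. Lemma \ref{Losc} therefore gives $z_{k+1}$ satisfying \eqref{ind} at level $k+1$ and
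\[
\bR_{k+1}\le3\delta_{k+1}\bI,\qquad |\B_{k+1}-\B_k|\le\delta_k/2,\qquad \vr|\vv_{k+1}-\vv_k|^2\le C\tr\bR_k .
\]

Hence $z_k$ converges uniformly outside a negligible set, and the limit has $\bR=0$ and $\G=0$. It is a bounded weak solution with the same end values. It belongs to $C(I;L^2(\Om))$, and its energy is $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Necessity is Lemma \ref{Lnec}. Assume \eqref{inv}. Corollary \ref{Cpath} gives $(\B,\E)$ on $(0,T)$. We next find a continuous solution of \eqref{L1} with the required end values and $\vr>0$.

In the incompressible case, interpolate $\vv$ linearly and put $\bS=-\RR(\vv^1-\vv^0)/T$. In the compressible case, let $g$ be the standard Gaussian on $\R^3$, and put $f^i(x,\vw)=\vr^i(x)g(\vw-\vv^i(x))$. The moments of free transport,
\[
\int_{\R^3}(1,\vw,\vw\otimes\vw)\,f^i\big(x-(t-iT)\vw,\vw\big)\,d\vw,\qquad i=0,1,
\]
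solve \eqref{L1} and have positive density. They are continuous and take the prescribed density and momentum at $t=iT$. A change of variables shows that they are smooth for $t\ne iT$. Blend the two by a smooth cut-off in time that is constant near $0$ and $T$, and apply \eqref{corr}.

We now have a subsolution. Let $L$ exceed $1$, $\sup\vr$ and $\sup(|\B|+2|\G|^{1/2})$. By Lemmas \ref{Lalg}(a) and \ref{Losc}, we can replace it by one with $\vr,|\B|\le L$ and $|\G|^{1/2}\le c_0/L$. Add a large constant multiple of $\bI$ to $\bS$, so that $\bR\ge\bI$. Proposition \ref{Pci} gives a solution for every large constant $\Gamma$, and different constants give different solutions.
\end{proof}

\section{Admissible solutions and Taylor relaxation}\label{adm}

A \emph{Taylor state} is a solenoidal field $\B_*$ that minimizes $\|\B\|_2$ in its class for the relation $\sim$. If $\av{\B_*}\ne0$, it is constant. If the mean and the helicity vanish, it is zero. Otherwise it is an eigenfield of $\curl$ with eigenvalue $2\pi\,{\rm sgn}\,\HH(\B_*)$. In all cases $\Div\bM(\B_*)=0$.

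We call a solution \emph{relaxed} if $\vr$ and $\vv$ are constant and $\B=\B_*(x-t\vv)$ for a Taylor state $\B_*$. Such solutions have the least energy compatible with the invariants \eqref{inv}. We call a solution \emph{admissible} if, outside a null set of times, its energy is non-increasing and does not exceed the initial energy.

\begin{Theorem}\label{T2}
Let $\vv_0,\B_0$ be smooth solenoidal fields with energy $\EE_0$, and let $\ep>0$. There are $T<\infty$ and infinitely many bounded weak solutions of \eqref{I} on $[0,\infty)$ with these data, all equal on some initial time interval, such that:
\begin{itemize}
\item outside a finite set of times, the energy is non-increasing on $(0,\infty)$ and at most $\EE_0+\ep$;
\item for $t\ge T$ the solution is relaxed, with $\B_*\sim\B_0$.
\end{itemize}
\end{Theorem}

\begin{Corollary}\label{Cdense}
For a dense set of solenoidal data in $L^2(\Om)$, system \eqref{I} has infinitely many admissible bounded weak solutions on $[0,\infty)$ that are relaxed after a finite time.
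\end{Corollary}
\begin{proof}
Restart the solutions of Theorem \ref{T2} at a small time $t>0$ that is not exceptional. By weak continuity and the energy bound, $\limsup_{t\to0}\|(\vv,\B)(t)-(\vv_0,\B_0)\|_2^2\le2\ep$.
\end{proof}

\begin{Remark}
One cannot take $\ep=0$ in the theorem, nor all data in the corollary. By weak--strong uniqueness, a smooth steady state is the only admissible solution with its data. The corollary does show that every steady state that is not relaxed is unstable in $L^2$ within the class of admissible bounded solutions. We do not claim that all admissible solutions relax, or that ours are limits of viscous resistive flows. The energy inequality is meant in its integrated form, as in \cite{FL}.
\end{Remark}

The proof alternates two processes. A weak friction first brings the fluid to rest, with the field frozen in. Slow reconnection then lowers the magnetic energy a little.

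\subsection{Reconnection with control of the energy}

Let $\DD(\B)=\|\B\|_2^2-\|\B_*\|_2^2$, where $\B_*\sim\B$ is a Taylor state.

\begin{Lemma}\label{Lcurve}
Every smooth solenoidal $\B$ is joined to a Taylor state by a curve of smooth fields $\B_\sigma\sim\B$, $0\le\sigma\le\pi/2$, continuous in the uniform norm, with
\[
\DD(\B_\sigma)=\DD(\B)\cos^2\sigma,\qquad \|\B_\sigma-\B\|_2\le4\sigma\,\DD(\B)^{1/2}.
\]
\end{Lemma}
\begin{proof}
If $\av\B\ne0$ or $\HH(\B)=0$, take $\B_\sigma=\av\B+(\B-\av\B)\cos\sigma$.

Otherwise let $\lambda=2\pi\,{\rm sgn}\,\HH(\B)$. Write $\B=\alpha\mathbf Y+\mathbf Z$, where $\alpha\ge0$, $\curl\mathbf Y=\lambda\mathbf Y$, $\|\mathbf Y\|_2=1$, and $\mathbf Z$ is orthogonal to this eigenspace. Put $\B_\sigma=\alpha_\sigma\mathbf Y+\mathbf Z\cos\sigma$, where $\alpha_\sigma\ge0$ and
\[
\alpha_\sigma^2=\alpha^2+\lambda\HH(\mathbf Z)\sin^2\sigma=\alpha^2\cos^2\sigma+\lambda\HH(\B)\sin^2\sigma .
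\]
Then $\HH(\B_\sigma)=\HH(\B)$ and $\DD(\B_\sigma)=(\|\mathbf Z\|_2^2-\lambda\HH(\mathbf Z))\cos^2\sigma$. The next eigenvalue of $\curl$ is $\sqrt2\lambda$, so $\|\mathbf Z\|_2^2\le4\DD(\B)$. Finally $|\alpha_\sigma-\alpha|\le|\alpha_\sigma^2-\alpha^2|^{1/2}\le\sigma\|\mathbf Z\|_2$.
\end{proof}

\begin{Lemma}\label{Lshadow}
Let $\B_\sigma$, $0\le\sigma\le\sigma_1$, be a continuous curve in $C(\Om;\R^3)$ of mutually equivalent solenoidal fields, and let $\ep>0$. Its ends are joined by a Faraday path that stays within $L^2$-distance $\ep$ of the curve.
\end{Lemma}
\begin{proof}
By connectedness it suffices to prove a local statement. Given a continuous solenoidal $\B^0$, every $\B^1\sim\B^0$ that is uniformly close enough to $\B^0$ is joined to it by a Faraday path with $\|\B(t)-\B^0\|_2\le\ep$. If $\B^0=0$, this follows from Corollary \ref{Cpath}. Assume $\B^0\ne0$. Constants may now depend on $\|\B^0\|_\infty$.

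Fix a small $r>0$. Take a smooth partition of unity $\chi_1,\dots,\chi_J$, with $\chi_j$ supported in a cube $x_j+(-r,r)^3$. Take also a smooth field $\vb$, supported in a cube $x_0+(-r,r)^3$, with $\int\vb\cdot\B^0\dx\ne0$. Put
\[
h(\A)=\int_\Om\A\cdot(2\B^0+\curl\A)\dx .
\]
The field $\va$ of \eqref{a} satisfies $h(\va)=0$. If $\B^1$ is close enough to $\B^0$, depending on $r$, there are small numbers $\lambda_j$, with $\lambda_0=\lambda_J=0$, such that
\[
\A_j=(\chi_1+\dots+\chi_j)\va+\lambda_j\vb\qquad\text{satisfies}\qquad h(\A_j)=0 .
\]
Indeed, this is a quadratic equation for $\lambda_j$ with a small constant term and a linear coefficient bounded away from zero. It remains to join $\B^0+\curl\A_{j-1}$ to $\B^0+\curl\A_j$.

Let $\theta_1$ and $\theta_2$ rise smoothly from $0$ to $1$ on $[-1,-\frac12]$ and $[\frac12,1]$ respectively. Put
\[
\A=\A_{j-1}+\theta_1(t)\chi_j\va+\theta_2(t)(\lambda_j-\lambda_{j-1})\vb,\qquad \B=\B^0+\curl\A,\qquad \E=-\p_t\A .
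\]
We may assume $|\B-\B^0|+|\E|\le r$. We have $2\iint\E\cdot\B\dx\dt=h(\A_{j-1})-h(\A_j)=0$.

Let $x(t)$ be a smooth curve of bounded speed, equal to $x_j$ for $t\le-\frac12$ and to $x_0$ for $t\ge\frac12$. Define $\Theta(t,y)=(t,x(t)+ry)$ for $y\in[-1,1]^3$. The image of $\Theta$ contains the support of $\E$. The form $\Theta^*F$ has magnetic part $r^2\B$ and electric part $r(\E+x'(t)\times\B)$, so $|\Theta^*F|\le Cr$.

Apply Corollary \ref{Creg} to $\Theta^*F$ and transform back. We obtain a Faraday path. At each time it differs from $\B$ only in a cube of side $2r$, where its magnetic field is at most $Cr/r^2$. Its $L^2$-distance from $\B^0$ is therefore at most $Cr^{1/2}$, which is less than $\ep$ for small $r$.
\end{proof}

\subsection{Approach to equilibrium}

By Galilean invariance we assume $\av{\vv_0}=0$. Let $0<\ep<1$. In the rest of this section $C$ depends only on $\EE_0$. An \emph{$\ep$-path} is a finite sequence of incompressible subsolutions on consecutive intervals, with matching end values, such that at all times
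\[
\|\bR\|_1+\|\G\|_1\le C\ep,\qquad \EE\le\EE_0+C\ep .
\]

Relaxing a frozen-in field by friction is an idea of Moffatt \cite{Mo}. We use a dry friction, whose stress is small in $L^1$ but which controls the maximal strain.

\begin{Lemma}\label{Lfric}
Let $(\vv^0,\B^0)$ be smooth and solenoidal, with $\av{\vv^0}=0$ and energy at most $\EE_0$. There is an $\ep$-path from it to a smooth state $(0,\B^1)$ of no larger energy, with $\B^1\sim\B^0$. Moreover, there is a smooth symmetric $\bS^1(x)$ such that $\Div\bS^1$ is a gradient and $\|\bS^1-\bM(\B^1)\|_1\le C\ep$.
\end{Lemma}
\begin{proof}
Let $N$ and $\tau$ be large. Let $J$ be the Fourier multiplier with symbol $\chi(k/N)$, where $\chi\in C_c^\infty(\R^3;[0,1])$ is even and equals $1$ near $0$. It is bounded on $L^1$ uniformly in $N$, and $\|f-Jf\|_q\le CN^{-1}\|\nabla f\|_q$ for $q=1,2$.

Let $\bD$ denote the symmetric gradient. Choose an even $q$ such that $\|\bD\vu\|_\infty\le2\|\bD\vu\|_q$ on the finite-dimensional range of $J$, and put
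\[
\Sigma(\vu)=\ep\big(\tau^{-q}+\|\bD\vu\|_q^q\big)^{\frac1q-1}|\bD\vu|^{q-2}\bD\vu .
\]
Then $\|\Sigma\|_1\le\ep$ and $\int\Sigma:\bD\vu\dx\ge\ep(\|\bD\vu\|_q-1/\tau)$. With data $(\vv^0,\B^0)$ we solve
\begin{gather*}
\p_t\vv+\Div\bS+\nabla\Pi=0,\qquad \Div\vv=0,\qquad \p_t\B+\curl\E=0,\\
\vu=J\vv,\qquad \bS=J\big(\vu\otimes\vu+\bM(\B)-\Sigma(\vu)\big),\qquad \E=-\vu\times\B .
\end{gather*}
Here $\vv-\vv^0$ stays in a finite-dimensional space, and $\B$ is transported by the flow of $\vu$. The usual fixed point argument gives a smooth solution. It is global, because $\frac{d}{dt}\EE=-\int\Sigma:\bD\vu\dx\le0$. This identity also gives
\begin{equation}\label{lip}
\int_0^\tau\|\bD\vu\|_\infty\dt\le2(\EE_0/\ep+1).
\end{equation}

Test the equations with $-\Delta\vv$ and $-\Delta\B$. The friction term has the good sign, by monotonicity. With $U=(\p_ju_i)_{ij}$ and $W=(\p_jB_i)_{ij}$ we obtain
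\[
\frac12\frac{d}{dt}\big(\|\nabla\vv\|_2^2+\|\nabla\B\|_2^2\big)\le\int_\Om U:\big(WW^T-W^TW-U^TU+W^2\big)\dx .
\]
The first three matrices in the bracket are symmetric. For the last one we use Betchov's identity $\int\tr(\nabla\mathbf f)^3\dx=3\int\det\nabla\mathbf f\dx=0$, valid for solenoidal periodic $\mathbf f$. Taking $\mathbf f=\B+s\vu$ and differentiating at $s=0$ gives $\int U^T:W^2\dx=0$. Hence $\int U:W^2\dx=2\int\bD\vu:W^2\dx$.

The right-hand side is therefore at most $C\|\bD\vu\|_\infty(\|\nabla\vv\|_2^2+\|\nabla\B\|_2^2)$. By \eqref{lip}, $\|(\vv,\B)\|_{H^1}\le K$ on $[0,\tau]$, with $K$ independent of $N$ and $\tau$. Consequently
\[
\|\bR\|_1+\|\G\|_1\le C\ep+CK^2/N ,
\]
and we have an $\ep$-path for large $N$.

By \eqref{lip}, there is an interval of length $3$ in $[0,\tau]$ on which $\int\|\bD\vu\|_\infty\dt\le C/(\ep\tau)$. Choose $t_1$ in its first third and $t_2$ in its last third, with $\|\bD\vu(t_i)\|_\infty\le C/(\ep\tau)$. Put $\B^1=\B(t_2)$. Korn's inequality gives $\|\vu\|_{W^{1,4}}\le C\|\bD\vu\|_\infty$, whence $\|\p_t\B\|_2\le CK\|\bD\vu\|_\infty$. For large $\tau$ and $N$ we thus have
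\[
\|\vv(t_1)\|_2+\|\vv(t_2)\|_2+\int_{t_1}^{t_2}\|\vv\|_2\dt+\sup_{[t_1,t_2]}\|\B-\B^1\|_2\le\ep .
\]
Integrating the momentum equation in time, we see that
\[
\bS^1=\frac1{t_2-t_1}\Big(\int_{t_1}^{t_2}\bS\dt+\RR\big(\vv(t_2)-\vv(t_1)\big)\Big)
\]
has the stated properties.

Stop at $t_2$. Append a unit interval on which $\vv$ decreases linearly to $0$, with $\B=\B^1$, $\E=0$ and $\bS=\bS^1+\RR\vv(t_2)$. Lemma \ref{Lnec} gives $\B^1\sim\B^0$.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}

Apply Lemma \ref{Lfric} to $(\vv_0,\B_0)$. If $\B^1$ is not a Taylor state, follow the curve of Lemma \ref{Lcurve} from $\B^1$ up to
\[
\sigma_1=\min\{\pi/2,\ \ep\,\DD(\B^1)^{-1/2}\}.
\]
Lemma \ref{Lshadow} gives a Faraday path with the same ends and $\|\B-\B^1\|_2\le5\ep$. Run it so slowly that $|\E|\le\ep$. Together with $\vv=0$ and $\bS=\bS^1$, it is an $\ep$-path.

It ends at a smooth state at rest. Either this is a Taylor state, or $\DD$ has dropped by $\DD(\B^1)\sin^2\sigma_1\ge4\ep^2/\pi^2$. Repeat the two steps. Since Lemma \ref{Lfric} does not increase the energy, finitely many rounds give an $\ep$-path on some $[0,T]$ from $(\vv_0,\B_0)$ to $(0,\B_*)$.

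On each piece let $s=|\G|^{1/2}$ and $L=1+\sup(|\B|+2s)$. Lemmas \ref{Lalg}(a) and \ref{Losc} give a subsolution with the same end values and
\[
|\G'|^{1/2}\le c_0\ep/L,\qquad |\vv'-\vv|,\ |\B'-\B|\le2s+\ep,\qquad |\bR'-\bR|\le Cs(|\B|+s)+\ep .
\]
Add $(|\bR'|+\ep)\bI$ to its stress, which only changes the pressure. Since $\|s\|_2^2\le C\ep$, the new subsolution $z$ satisfies $\av{e(z)}\le\EE_0+C\sqrt\ep$. It also satisfies the hypotheses of Proposition \ref{Pci} with $\delta=\ep$.

Choose a continuous non-increasing $\Gamma$ on $[0,T]$ with $\av{e(z)}\le\Gamma\le\EE_0+2C\sqrt\ep$. Apply Proposition \ref{Pci} on each piece, concatenate, and continue by the steady state $(0,\B_*)$. By weak lower semicontinuity, the energy does not increase at $T$. Keeping the solution on the first piece and varying $\Gamma$ on the others gives infinitely many solutions. As $\ep$ is arbitrary, the theorem is proved. \qed

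\section{Extension to compressible fluid flows}\label{ext}

\begin{Theorem}\label{T3}
Let $\gamma>1$. The conclusions of Theorem \ref{T2} hold for system \eqref{C} and all smooth data $[\vr_0,\vv_0,\B_0]$ with $\vr_0>0$ and $\Div\B_0=0$.

The data for which \eqref{C} has infinitely many admissible bounded weak solutions that are relaxed after a finite time are dense among all finite energy data. The topology is that of $(\vr,\sqrt\vr\,\vv,\B)\in L^\gamma\times L^2\times L^2$.
\end{Theorem}

We again assume that the total momentum is zero. Since the pressure is no longer free, smallness of $\bR$ in $L^1$ is not enough. On the other hand, $\G$ can now be removed at almost no cost in energy, by means of thin layers of low density.

\begin{Lemma}\label{Lvac}
For $\eta>0$, every $\zeta\in\ZZ$ is the barycentre of a laminate $\nu$ with $\int e\,d\nu<e(\zeta)+\eta$, whose atoms satisfy $\G'=0$, $\bR'\ge\bR-\eta\bI$, $\vr'\le\vr+\eta$ and $|\B'|\le|\B|+\eta$.
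\end{Lemma}
\begin{proof}
Assume $\G\ne0$. After a small splitting of type (I) we may assume $\B\ne0$, so that $\G=-\vw\times\B$ for some $\vw$. Let $\theta>0$ be small and $k=\theta^{3/2}$. Take the weights $\nu_1=1-\theta$, $\nu_2=\theta$, and
\[
\vr_1=\frac{1-\theta k}{1-\theta}\vr,\qquad \vr_2=k\vr,\qquad a_1=-\frac k{1-k},\qquad a_2=\frac{1-\theta k}{\theta(1-k)} .
\]
Then $\sum\nu_i\vr_i=\vr$, $\sum\nu_ia_i=1$, $\sum\nu_i\vr_ia_i=0$, and $\mu:=\sum\nu_i\vr_ia_i^2=O(\theta^{1/2})$. Put
\[
\vv_i=\vv+a_i\vw,\quad \B_i=\B,\quad \E_i=-\vv_i\times\B,\quad \bS_i=\bS+\vr_i\vv_i\otimes\vv_i-\vr\vv\otimes\vv-\mu\vw\otimes\vw .
\]
These two states have barycentre $\zeta$. Their difference is of type (II), with $\mathbf V=\vv+\vw$, $\kappa=0$ and $\vn\perp\vw,\B$. They satisfy $\G_i=0$ and
\[
\bR_i=\bR+\big(p(\vr)-p(\vr_i)\big)\bI-\mu\vw\otimes\vw .
\]
As $\theta\to0$ we have $\vr_1\to\vr$, $\vr_2\to0$ and $\mu\to0$. The claims follow, the one on $e$ by \eqref{e}.
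\end{proof}

Below we use that, for any symmetric matrix field $\Xi$,
\begin{equation}\label{Xi}
(\Div\Div\Xi,\ -\Div\p_t\Xi,\ \p_t^2\Xi)\quad\text{solves \eqref{L1}.}
\end{equation}
In the next lemma $\B=\E=0$. Its proof combines the smoothing of dissipative solutions \cite{CVY}, at a scale growing linearly in time as in \cite{DW}, with restarts that keep the defect small as in \cite{FJL}.

\begin{Lemma}\label{Lfluid}
Let $\vr^0>0$ and $\vm^0$ be smooth, with $\av{\vm^0}=0$ and energy $\EE^0$, and let $\ep>0$. On some compact time interval there is a continuous solution of \eqref{L1} leading from $(\vr^0,\vm^0)$ to $(\av{\vr^0},0)$, with $\vr>0$, $\bR\ge-\ep\bI$ and $\av e\le\EE^0+\ep$.
\end{Lemma}
\begin{proof}
We use the existence of dissipative solutions of the isentropic Euler system, proved in \cite{BFH}; see \cite{FJL} for this formulation. For all finite energy data, \eqref{L1} has a global solution with $(\vr,\vm)$ weakly continuous and $\vr\ge0$, such that $\bR(t)$ is a positive semi-definite matrix-valued measure and
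\[
\EE(t)+c_\gamma\av{\tr\bR(t)}\le\EE(0)\qquad\text{for a.e. }t .
\]
Here $c_\gamma>0$, and we may assume $c_\gamma\le\min\{\frac12,\frac1{3(\gamma-1)}\}$. By following the local classical solution first, we obtain such a solution from $(\vr^0,\vm^0)$ that is smooth near $t=0$.

Average its Galilean boosts
\[
(\vr,\ \vm+\vr\vw,\ \bS+\vm\otimes\vw+\vw\otimes\vm+\vr\vw\otimes\vw)(t,x-t\vw)
\]
over $\vw$, against a centred Gaussian of small variance. The initial density and momentum do not change. A boost translates $\bR$ and adds $\frac12\av\vr|\vw|^2$ to $\EE$. As functions of $(\vr,\vm,\bS)$, the matrix $\bR$ is concave and the integrand of $\EE+c_\gamma\av{\tr\bR}$ is convex. So the average satisfies
\[
\bR\ge0,\qquad \EE(t)+c_\gamma\av{\tr\bR(t)}\le\EE(0)+\ep .
\]
The averaging is a convolution in $x$ with Gaussian-type kernels of width proportional to $t$. Hence $\vr>0$. In every $C^k(\Om)$, the pair $(\vr,\vm)$ is locally Lipschitz in time, $\bS$ is locally bounded in time, and $(\vr-\av\vr,\vm,\bS-\av\bS)\to0$ as $t\to\infty$.

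If $\EE(t)$ ever falls to $\EE(0)-\ep$, stop at the first such time and start again from the smooth state reached. There can be only finitely many restarts. Throughout, $c_\gamma\av{\tr\bR}\le2\ep$, so that $\av e\le\EE^0+C(\gamma)\ep$.

In the last run, at a late time, cut off $(\vr-\av\vr,\vm,\bS-\av\bS)$ over a unit interval and apply \eqref{corr}. The changes are uniformly small. Then continue for a unit time with $(\av\vr,0,p(\av\vr)\bI)$.

It remains to make $\bS$ continuous in time. It is already continuous near both ends. Let $\theta(t)$ be a cut-off that vanishes near the ends and equals $1$ on a neighbourhood of all discontinuities. Let $\p_t^2\Upsilon=\bS$, and let $\Upsilon_h$ be the mollification of $\Upsilon$ in time at scale $h$. Add \eqref{Xi} with $\Xi=\theta(\Upsilon_h-\Upsilon)$. As $h\to0$, the fields $\vr$ and $\vm$ change by $o(1)$ uniformly. The new stress is continuous and equals $(1-\theta)\bS+\theta\bS_h+o(1)$. Since $\bR$ and $e$ are affine in $\bS$, the bounds persist up to $o(1)$. Renaming $\ep$ completes the proof.
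\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $0<\ep<1$. By Lemmas \ref{Lcurve} and \ref{Lshadow}, there is a Faraday path on $(0,1)$ from $\B_0$ to a Taylor state $\B_*$, with $\|\B\|_2^2\le\|\B_0\|_2^2+\ep$.

There is a smooth symmetric $\mathsf N$ on $[0,1]\times\Om$ with
\[
\mathsf N\ge\bM(\B),\qquad \av{\tr(\mathsf N-\bM(\B))}\le\ep\quad\text{at all times}.
\]
Indeed, by compactness of $[0,1]$, there is a continuous cut-off $\chi$, supported where $\B$ is continuous, that equals $1$ on all but an arbitrarily small part of every slice. The field $\chi\bM(\B)+(1-\chi)(\sup|\B|^2)\bI$ is continuous, and we approximate it from above by a smooth one.

Run the Faraday path in a short time $\tau$. For the fluid variables, take the classical solution of the Euler system with data $(\vr_0,\vv_0)$ and add \eqref{Xi}, where $\p_t^2\Xi=\mathsf N(t/\tau,\cdot)$ and $\Xi(0)=\p_t\Xi(0)=0$. This changes $\vr$ and $\vm$ by $O(\tau)$, and they remain smooth.

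After time $\tau$ keep $\B=\B_*$ and $\E=0$. Use Lemma \ref{Lfluid} for the fluid, adding the divergence-free field $\bM(\B_*)$ to its stress.

For small $\tau$, both subsolutions satisfy $\bR\ge-\ep\bI$ and $\av e\le\EE_0+C\ep$. Add $3\ep\bI$ to $\bS$, and let $L=2+\sup(\vr+|\B|)$. Lemmas \ref{Lvac} and \ref{Losc} then give subsolutions with the same end values and $\av e\le\EE_0+C\ep$, which satisfy the hypotheses of Proposition \ref{Pci} with $\delta=\ep$. The first assertion follows as in the last paragraph of the proof of Theorem \ref{T2}.

For the second assertion, let $\ep\to0$ and restart the solutions at sufficiently small positive times. The new data $(\vr,\vm,\B)$ converge weakly to $(\vr_0,\vr_0\vv_0,\B_0)$, and $\limsup\EE\le\EE_0$. Each of the three parts of the energy is weakly lower semicontinuous, so each converges. By uniform convexity, $\vr\to\vr_0$ in $L^\gamma$ and $\B\to\B_0$ in $L^2$. Then $\sqrt\vr\,\vv$ converges weakly to $\sqrt{\vr_0}\,\vv_0$ in $L^2$, with convergence of norms, hence strongly. Since smooth data with positive density are dense, the proof is complete.
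\end{proof}

\end{document}
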